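\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,geometry,parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Haus}{\mathcal{H}^{d-1}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Id}{Id}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Surface diffusion with junctions]{Global weak solutions and weak-strong uniqueness for surface diffusion with junctions}
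\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop a weak solution theory for the surface diffusion flow of partitions
into any number of phases. In every dimension, each periodic partition of finite
perimeter generates a global varifold solution whose hidden energy stays below
any prescribed positive threshold. All weak solutions agree with a classical
solution for as long as the latter exists, and they obey a stability estimate.
The classical solution may have triple junctions in any dimension and quadruple
points in three dimensions, where its second fundamental form is allowed to be
unbounded. The proof combines a matrix potential for the fluxes with a paired
calibration into which a Hardy inequality is built.

\medskip
\noindent\textbf{Mathematical Subject Classification (MSC 2020)}:
53E40 (primary); 35A02; 35D30; 49Q20 (secondary)
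\end{abstract}

\maketitle

\section{Introduction}

In many solids, atoms travel much faster along interfaces than through the bulk.
The interfaces then move by surface diffusion, a law which
Mullins~\cite{Mullins} derived to explain the shape of a surface near a junction
of three interfaces. We study this law for a partition of space into phases
$\Omega_1(t),\dots,\Omega_N(t)$. Let $\Sigma_{ij}$ be the interface between
$\Omega_i$ and $\Omega_j$, and $\sigma_{ij}=\sigma_{ji}>0$ its surface tension.
We write $\nu_{ij}$ for its unit normal pointing out of $\Omega_i$,
$H_{ij}=\div_\Sigma\nu_{ij}$ for its mean curvature and $V_{ij}$ for its normal
velocity. The equation reads
\begin{equation}\label{eq:sd}
  V_{ij}+\div_\Sigma J_{ij}=0,\qquad J_{ij}=-\nabla_\Sigma H_{ij}
  \qquad\text{on }\Sigma_{ij}(t).
\end{equation}
Where three phases $i,j,k$ meet, one requires
\begin{equation}\label{eq:junction}
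  \sum_{\rm cyc}\sigma_{ij}\nu_{ij}=0,\qquad
  \sum_{\rm cyc}\sigma_{ij}H_{ij}=0,\qquad
  \sum_{\rm cyc}\sigma_{ij}\nabla_\Sigma H_{ij}=0,
\end{equation}
the sums running over $ij$, $jk$, $ki$. The first condition balances the forces
and the second expresses the continuity of the chemical potentials. Given these
two, the third is the usual balance of fluxes, which says that the conormal
derivatives of $H_{ij}$, $H_{jk}$, $H_{ki}$ coincide. Indeed, its components
along the junction follow from the second condition, and the force balance is
the only linear relation between the three conormals.

The analytical results on \eqref{eq:sd}--\eqref{eq:junction} that we know of
concern classical solutions. Garcke and Novick-Cohen~\cite{GNC} derived the
system formally from degenerate Cahn--Hilliard equations and solved it for a
short time in the plane. Garcke and G\"o\ss wein~\cite{GG1} proved short-time
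existence for three hypersurfaces with a common boundary. Standard double
bubbles are asymptotically stable, by Abels, Arab and Garcke~\cite{AAG} in the
plane and by Garcke and G\"o\ss wein~\cite{GG2} in higher dimensions. More
complicated clusters are computed numerically in~\cite{BGN}.

A classical description ends when an interface collapses or two junctions
collide. Even a single surface can pinch off, see~\cite{Wheeler}. One therefore
wants a notion of solution which exists for all times and which does not depart
from the classical evolution prematurely. For two phases, Kroemer and
Laux~\cite{KL} introduced weak solutions in the class of sets of finite
perimeter. They proved weak-strong uniqueness and stability for smooth closed
curves in the plane and for stationary hypersurfaces, but did not construct weak
solutions. Cicalese, Fusco, Julin and Kubin~\cite{CFJK} showed that a minimizing
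movements scheme is consistent with the smooth two-phase flow in three
dimensions. Neither work allows junctions. For the second-order mean curvature
flow, weak-strong uniqueness with triple junctions was proved by Fischer,
Hensel, Laux and Simon~\cite{FHLS} for planar networks and by Hensel and
Laux~\cite{HL1} for double bubbles in three dimensions. For the two-phase
Mullins--Sekerka flow, see~\cite{HS,FHLS2}.

We establish both global existence and weak-strong uniqueness for
\eqref{eq:sd}--\eqref{eq:junction}. The starting point is that this system is an
$H^{-1}$ gradient flow of the interfacial energy, cf.~\cite{TC,GNC}:
\[
  \frac{d}{dt}\sum_{i<j}\sigma_{ij}\Haus(\Sigma_{ij})
  =-\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}|J_{ij}|^2\,d\Haus .
\]
Theorem~\ref{thm:existence} provides a global weak solution for every initial
partition of finite perimeter, for all $N$ and in all dimensions $d$.
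Theorem~\ref{thm:stability} shows that classical solutions are unique and stable
in the same class of weak solutions. It applies to networks with triple
junctions in the plane, to clusters with triple lines and quadruple points in
space, and to clusters with triple junctions in higher dimensions. For $d\le3$
these are all the types of junction permitted by Plateau's laws. Nothing is
assumed about the topology of the weak solution.

The first idea is to describe all fluxes by one antisymmetric matrix field $A$.
The vector field $B=\div A$ is divergence free, and it moves \emph{any} interface
with the tangential flux $A\nu$. This yields a weak formulation which contains
\eqref{eq:junction} but mentions neither curvatures nor junctions. It also
removes the need to invert the Laplacian on the weak interface, as is done
in~\cite{KL}. We show that the conditions \eqref{eq:junction} allow the fluxes
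of a classical solution to be written in this way. The reason is geometric: at a
junction the vectors $\sigma_{ij}\nu_{ij}$ are the edges of a simplex, and the
vectors $\sigma_{ij}J_{ij}$ describe an infinitesimal rigid motion of it.

The second idea concerns the relative energy. We use the paired calibrations of
Lawlor and Morgan~\cite{LM} in the dynamic form introduced in~\cite{FHLS} and
adapted to volume-preserving flows in~\cite{Laux,KL}. We separate the two tasks
of such a calibration. One family of vector fields is regular enough to be
differentiated along the flow, but obeys no length constraint. A rougher
correction of it obeys the constraint and serves only to prove coercivity. This
separation lets us treat quadruple points, where the interfaces cannot be
expected to be $C^2$, see Remark~\ref{rem:corner}. The error terms then carry
singular weights, which we absorb by means of an explicit vector field that
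proves a Hardy inequality for arbitrary partitions.

Let us also state the limits of these results. Our weak solutions may carry
hidden interfaces. Their energy can be made as small as we please, but we do not
show that it vanishes beyond the classical regime. The existence of the
classical solution is a hypothesis of Theorem~\ref{thm:stability}, and we do not
count the derivatives that are needed. Finally, all interfaces move by
\eqref{eq:sd}; the coupling with grain boundaries that move by mean curvature is
not covered.

\section{Definitions and notation}

Let $d,N\ge2$. We work on a flat $d$-dimensional torus $\T$ of arbitrary side
length, which accommodates any bounded cluster in $\R^d$. As in~\cite{FHLS}, we
assume that
\begin{equation}\label{eq:sigma}
  \sigma_{ij}=|q_i-q_j|\quad\text{for affinely independent points }
  q_1,\dots,q_N\in\R^{N-1}.
\end{equation}
This includes equal surface tensions, and for $N=3$ it is the strict triangle
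inequality. Our conventions are $(\nabla B)_{ab}=\partial_bB_a$ and
$(\div A)_a=\sum_b\partial_bA_{ab}$. For a unit vector $p$ we put
\[
  \nabla^pu\coloneqq(\Id-p\otimes p)\nabla u,\qquad
  \div^pB\coloneqq\div B-p\cdot\nabla B\,p .
\]

We first describe classical solutions. Fix $\alpha\in(0,1)$ and $T^*<\infty$. Let
$Z\subset\T\times[0,T^*]$ be a finite, possibly empty, union of disjoint smooth
curves $t\mapsto(z(t),t)$, which we call \emph{vertices}. Let $r(x,t)$ be the
minimum of $1$ and the distances from $x$ to the points $z(t)$. We write
$u\in\cO^\beta$ if $u$ is smooth on $(\T\times[0,T^*])\setminus Z$ and, near each
vertex,
\[
  \big|\partial_t^m\nabla_x^k\,[u(z(t)+x,t)]\big|\le C_{m,k}|x|^{\beta-k}
  \qquad\text{for all }m,k\ge0 .
\]
For $\beta\in\{\alpha,1+\alpha\}$ we set $\cC^\beta\coloneqq C^\infty+\cO^\beta$.
Near a vertex, such a function is a polynomial in $x-z(t)$ of degree less than
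$\beta$, with coefficients smooth in $t$, plus a remainder in $\cO^\beta$. The
class $\cC^\alpha$ is closed under products and under composition with smooth
functions. Moreover,
\[
  \cC^{1+\alpha}\subset C^1,\quad
  \nabla\cC^{1+\alpha}\subset\cC^\alpha\subset\cO^0\subset\cO^{\alpha-1},\quad
  \nabla\cC^\alpha\subset\cO^{\alpha-1},\quad
  \cO^\beta\cO^\gamma\subset\cO^{\beta+\gamma}.
\]
If $Z=\emptyset$, all these classes equal $C^\infty$.

\begin{definition}[Regular cluster]\label{def:regular}
Given $f_1,\dots,f_N\in\cC^{1+\alpha}$, put
\[
  \vartheta_i\coloneqq\max_jf_j-f_i,\qquad
  I(x,t)\coloneqq\{i:\vartheta_i(x,t)=0\}.
\]
Suppose that
\begin{enumerate}[(i)]
\item at every point, the vectors $\nabla f_i(x,t)$, $i\in I(x,t)$, are affinely
  independent;
\item $Z$ is the set where $\#I\ge4$, and it is empty unless $d=3$.
\end{enumerate}
Then the sets $\Omega_i^*\coloneqq\{I=\{i\}\}$ form a \emph{regular cluster},
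with indicator functions $\chi_i^*$ and interfaces
$\Sigma_{ij}^*\coloneqq\{\vartheta_i=\vartheta_j=0\}$.
\end{definition}

Fix a point $(x_0,t_0)$ and let $I=I(x_0,t_0)$. We call the phases in $I$
\emph{present} and the others \emph{absent}. In a small neighborhood, called a
\emph{patch}, $\vartheta_k$ is bounded away from zero for absent $k$. If
$(x_0,t_0)\notin Z$, we keep the patch away from $Z$. For $i_0\in I$, the
differences $f_i-f_{i_0}$, $i\in I\setminus\{i_0\}$, completed by linear
functions, form a chart $y=y(x,t)$. In this chart the cluster is a fixed
polyhedral cone. At a vertex the chart is defined along the whole curve $z(t)$.
Rescaling dyadic annuli shows that it preserves the classes $\cO^\beta$. Hence
its inverse $x(y,t)$ is of class $\cC^{1+\alpha}$, and it also preserves
$\cC^\alpha$ and $\cC^{1+\alpha}$. In every patch, the cluster is therefore
transported by the vector field
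\begin{equation}\label{eq:B0}
  B_0\coloneqq\partial_tx(y,t)\in\cC^{1+\alpha}.
\end{equation}
The normal $\nu^*_{ij}$ is the restriction of the field
$n_{ij}\coloneqq\nabla(f_j-f_i)/|\nabla(f_j-f_i)|$, which is of class
$\cC^\alpha$ near $\Sigma^*_{ij}$.

Conversely, the existence of such charts is all that
Definition~\ref{def:regular} asks. Local families $(f_i)$ can be glued by a
partition of unity, because at each point the gradients of their present members
form simplices with parallel, equally oriented edges.

\begin{definition}[Classical solution]\label{def:classical}
A regular cluster is a \emph{classical solution} on $[0,T^*]$ if each mean
curvature $H^*_{ij}$ is the restriction to $\Sigma_{ij}^*\setminus Z$ of a
function in $\cC^{1+\alpha}$, and \eqref{eq:sd}--\eqref{eq:junction} hold
outside $Z$.
\end{definition}

\begin{remark}\label{rem:corner}
Without vertices, this is simply a solution that is smooth up to the junctions.
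At a vertex, smoothness would be an unnatural hypothesis. Consider the
tetrahedral cone with equal surface tensions. Its six sectors have the opening
angle $\phi_0=\arccos(-1/3)$. Let $\lambda=\pi/\phi_0\approx1.64$. Take the
normal displacement $r^\lambda\cos(\lambda\phi)$, in polar coordinates, on the
consecutive sectors $12$, $23$, $34$, $41$, and zero on $13$ and $24$. It is
harmonic, and its conormal derivatives and cyclic sums vanish on the triple
lines. It thus solves the linearized problem, although its second derivatives
are unbounded. Definition~\ref{def:classical} admits such terms, both in the
interfaces and in their mean curvatures.
\end{remark}

We turn to weak solutions. A \emph{partition} is a map
$\chi\in BV(\T;\{0,1\}^N)$ with $\sum_i\chi_i=1$. Its interfaces $\Sigma_{ij}$
are the intersections of the reduced boundaries of the phases. In the spirit
of~\cite{HL2,HS}, a \emph{varifold for $\chi$} is a family
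$\mu=(\mu_{ij})_{i<j}$ of finite nonnegative measures on
$\T\times\mathbb{S}^{d-1}$ such that
\begin{equation}\label{eq:gauss}
  \sum_i\int\chi_i\div\theta_i\,dx
  =\sum_{i<j}\int(\theta_i-\theta_j)(x)\cdot p\,d\mu_{ij}(x,p)
\end{equation}
for all smooth vector fields $\theta_1,\dots,\theta_N$. By mollification,
\eqref{eq:gauss} extends to continuous fields in $W^{1,1}$, and so to fields of
class $\cC^\alpha$. The basic example is $\mu^\chi$, where $\mu^\chi_{ij}$ is the
image of $\Haus|_{\Sigma_{ij}}$ under $x\mapsto(x,\nu_{ij}(x))$. We set
\[
  E(\mu)\coloneqq\sum_{i<j}\sigma_{ij}\,\mu_{ij}(\T\times\mathbb{S}^{d-1}),
  \qquad E(\chi)\coloneqq E(\mu^\chi).
\]
The energy $E(\chi)$ is the supremum of the left-hand side of \eqref{eq:gauss}
under the constraints $|\theta_i-\theta_j|\le\sigma_{ij}$. To see this,
approximate the Borel fields given on $\Sigma_{ij}$, $i<j$, by
$\theta_k=\sigma_{kj}\nu_{ij}$. Hence $E(\chi)$ is lower semicontinuous in $L^1$,
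and the \emph{hidden energy} $E(\mu)-E(\chi)$ is nonnegative.

If $A$ is an antisymmetric matrix field and $B=\div A$, then $\div B=0$ and
$\div(A^T\nabla\zeta)=B\cdot\nabla\zeta$. Thus \eqref{eq:gauss} gives
\begin{equation}\label{eq:flux}
  \sum_i\int\chi_i\,B\cdot\nabla\zeta_i\,dx
  =\sum_{i<j}\int Ap\cdot\nabla(\zeta_i-\zeta_j)\,d\mu_{ij}.
\end{equation}
On a smooth hypersurface, this says that
\begin{equation}\label{eq:flux-smooth}
  B\cdot\nu=-\div_\Sigma(A\nu).
\end{equation}

\begin{definition}[Weak solution]\label{def:weak}
A \emph{weak solution} with initial partition $\chi^0$ consists of an
$L^1$-continuous family of partitions $\chi(t)$ with $\chi(0)=\chi^0$, a weakly
measurable family $\mu(t)$ of varifolds for $\chi(t)$, defined for a.e.\ $t$,
and fluxes $J_{ij}(x,p,t)\in\R^d$ in $L^2(d\mu_{ij}\,dt)$ with
$J_{ij}\cdot p=0$. We require the following.
\begin{enumerate}[(i)]
\item For all $t$ and all $C^1$ functions $\zeta_1,\dots,\zeta_N$ of space and
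time,
\begin{equation}\label{eq:W1}
  \Big[\sum_i\int\chi_i\zeta_i\,dx\Big]_0^t
  =\int_0^t\Big(\sum_i\int\chi_i\partial_t\zeta_i\,dx
  +\sum_{i<j}\int J_{ij}\cdot\nabla(\zeta_i-\zeta_j)\,d\mu_{ij}\Big)dt'.
\end{equation}
\item For a.e.\ $t$ and all smooth antisymmetric $A$, with $B=\div A$,
\begin{equation}\label{eq:W2}
  \sum_{i<j}\sigma_{ij}\int\big(\div^pB+J_{ij}\cdot Ap\big)\,d\mu_{ij}=0 .
\end{equation}
\item With the convention $\mu(0)\coloneqq\mu^{\chi^0}$, for $s=0$ and for a.e.\
$s>0$,
\begin{equation}\label{eq:W3}
  E(\mu(t))+\int_s^t\sum_{i<j}\sigma_{ij}\int|J_{ij}|^2\,d\mu_{ij}\,dt'
  \le E(\mu(s))\qquad\text{for a.e.\ }t>s.
\end{equation}
\end{enumerate}
\end{definition}

Constant test functions in \eqref{eq:W1} show that each phase keeps its volume.

\section{Existence of weak solutions}

Our first main result is the following.

\begin{theorem}\label{thm:existence}
Let $d,N\ge2$, let $\chi^0$ be a partition and let $\delta>0$. Then there is a
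weak solution on $[0,\infty)$ with initial partition $\chi^0$ such that
\begin{equation}\label{eq:hidden}
  E(\chi(t))\le E(\mu(t))\le E(\chi(t))+\delta\qquad\text{for a.e.\ }t>0.
\end{equation}
\end{theorem}

Before proving it, we check that Definition~\ref{def:weak} encodes the equation
and all three junction conditions.

\begin{lemma}\label{lem:consistency}
Suppose that a weak solution is a regular cluster on $[0,T^*]$ and that
$\mu(t)=\mu^{\chi(t)}$ for a.e.\ $t$. Then \eqref{eq:sd}--\eqref{eq:junction}
hold outside $Z$.
\end{lemma}

\begin{proof}
All test functions are supported away from $Z$. Let $\tau$ be the outer conormal
of an interface $\Sigma$. By \eqref{eq:flux-smooth} and two integrations by
parts,
\[
  \int_\Sigma\div_\Sigma B=\int_\Sigma\nabla_\Sigma H\cdot A\nu
  +\int_{\partial\Sigma}\big(B\cdot\tau-H\,A\nu\cdot\tau\big).
\]
Every tangential field $X$ equals $A\nu$ for $A=X\otimes\nu-\nu\otimes X$. Hence
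\eqref{eq:W2}, tested away from the junctions, gives
$J_{ij}=-\nabla_\Sigma H_{ij}$. Integrating by parts in \eqref{eq:W1}, we obtain
\eqref{eq:sd} and the equality of the three conormal fluxes.

Let $\Gamma$ be a triple junction. Let $Q$ be an antisymmetric field which on
$\Gamma$ is the quarter turn of the normal plane that takes
$\nu_{ij},\nu_{jk},\nu_{ki}$ to the respective conormals. The number
$a=A\nu\cdot Q\nu$ is the same for all unit vectors $\nu$ in this plane. What is
left of \eqref{eq:W2} is
\[
  \int_\Gamma\Big(B\cdot Q\sum_{\rm cyc}\sigma_{ij}\nu_{ij}
  -a\sum_{\rm cyc}\sigma_{ij}H_{ij}\Big)=0 .
\]
Take $A=\zeta Q$, so that $a=\zeta$. If $\zeta=0$ on $\Gamma$, then
$B=Q\nabla\zeta$ is an arbitrary normal field on $\Gamma$, which gives the first
condition in \eqref{eq:junction}. General $\zeta$ then give the second, and the
third follows from the equality of the fluxes. These identities extend from
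a.e.\ $t$ to all $t$ by continuity.
\end{proof}

As in the constructions of Brakke~\cite{Brakke} and Kim and Tonegawa~\cite{KT}
for mean curvature flow, we move the partition by a smoothed ambient velocity.
Here the smoothing acts on the potential $A$.

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
\emph{Step 1: The regularized flow.}
Let $\mathbf H$ be the space of antisymmetric matrix fields in $H^k(\T)$, where
$k>d/2+3$, so that $\mathbf H\subset C^3$. Fix $\eps>0$. For a partition $\chi$,
the Lax--Milgram lemma gives a unique $A=A[\chi]\in\mathbf H$ with
\begin{equation}\label{eq:reg}
  \eps\langle A,A'\rangle_{\mathbf H}
  +\sum_{i<j}\sigma_{ij}\int\big(\div^p(\div A')+Ap\cdot A'p\big)\,d\mu^\chi_{ij}=0
  \qquad\text{for all }A'\in\mathbf H .
\end{equation}
It satisfies $\|A[\chi]\|_{\mathbf H}\le CE(\chi)/\eps$. Consider the ordinary
differential equation
\[
  \partial_t\Phi=\big(\div A[\chi^0\circ\Phi^{-1}]\big)\circ\Phi,\qquad\Phi(0)=\id,
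\]
in the open set of diffeomorphisms in $\id+C^1(\T;\R^d)$. By the area formula,
\[
  \int g\,d\mu_{ij}^{\chi^0\circ\Phi^{-1}}
  =\int g\Big(\Phi(x),\frac{n}{|n|}\Big)|n|\,d\mu_{ij}^{\chi^0},
  \qquad n=|\det\nabla\Phi|\,(\nabla\Phi)^{-T}p .
\]
Since $\mathbf H\subset C^3$, the linear and bilinear forms in \eqref{eq:reg} are
locally Lipschitz functions of $\Phi\in C^1$. So is $A\in\mathbf H$, and so is
the right-hand side of the differential equation, with values in $C^1$. Hence
there is a local solution.

Write $\chi^\eps=\chi^0\circ\Phi^{-1}$, $\mu^\eps=\mu^{\chi^\eps}$,
$A^\eps=A[\chi^\eps]$ and $J^\eps=A^\eps p$. The first variation formula and
\eqref{eq:reg} with $A'=A^\eps$ yield
\begin{equation}\label{eq:reg-energy}
  \frac{d}{dt}E(\chi^\eps)
  =-\sum_{i<j}\sigma_{ij}\int|J^\eps|^2\,d\mu^\eps_{ij}
  -\eps\|A^\eps\|_{\mathbf H}^2 .
\end{equation}
In particular $\|\div A^\eps\|_{C^2}\le CE(\chi^0)/\eps$. At the end of any
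bounded interval of existence, $\Phi$ therefore converges in $C^1$ to a
diffeomorphism. Thus the solution is global. By \eqref{eq:flux}, the triple
$(\chi^\eps,\mu^\eps,J^\eps)$ satisfies \eqref{eq:W1}.

\emph{Step 2: The limit $\eps\to0$.}
The partitions $\chi^\eps(t)$ are bounded in $BV$. By \eqref{eq:W1} and
\eqref{eq:reg-energy},
\[
  \Big|\int(\chi_i^\eps(t)-\chi_i^\eps(s))\zeta\,dx\Big|
  \le CE(\chi^0)|t-s|^{1/2}\|\nabla\zeta\|_\infty .
\]
Mollifying at the scale $|t-s|^{1/4}$ gives
$\|\chi^\eps(t)-\chi^\eps(s)\|_{L^1}\le CE(\chi^0)|t-s|^{1/4}$. Along a
subsequence, $\chi^\eps\to\chi$ in $L^1$, locally uniformly in time. Since the
masses of $\mu^\eps_{ij}(t)$ are uniformly bounded, we may also assume that
$\mu_{ij}^\eps\,dt$ converges weakly to a measure of the form $\mu_{ij}(t)\,dt$.
By Helly's theorem we may assume that the nonincreasing functions
$E(\chi^\eps(t))$ converge for every $t$. As $\T\times\mathbb S^{d-1}$ is compact,
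their limit equals $E(\mu(t))$ for a.e.\ $t$.

We use the following standard fact, see~\cite[Thm.~4.4.2]{Hutchinson}. If Radon
measures $m_n$ converge weakly to $m$ and $g_n$ is bounded in $L^2(m_n)$, then a
subsequence of $g_nm_n$ converges weakly to $gm$ for some $g\in L^2(m)$, and
$\int_U|g|^2dm\le\liminf\int_U|g_n|^2dm_n$ for open sets $U$. Applied to
$J^\eps$ and $\mu^\eps_{ij}\,dt$, it provides $J_{ij}$, and
\eqref{eq:reg-energy} gives \eqref{eq:W3}.

The relations \eqref{eq:gauss}, \eqref{eq:W1} and $J_{ij}\cdot p=0$ are linear in
$(\chi,\mu,J\mu)$ and pass to the limit. So does \eqref{eq:reg}, after
integration against a test function of time, because
\[
  \eps\int_0^T\|A^\eps\|_{\mathbf H}\,dt\le\big(\eps\,TE(\chi^0)\big)^{1/2}\to0 .
\]
Using countable dense sets of test fields, we obtain \eqref{eq:gauss} and
\eqref{eq:W2} outside a single null set of times. We have constructed a weak
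solution.

\emph{Step 3: Removing hidden interfaces.}
Let $e(t)$ be the right-continuous nonincreasing representative of $E(\mu(t))$,
and let
\[
  t_1\coloneqq\inf\{t:e(t)>E(\chi(t))+\delta\}.
\]
If $t_1=\infty$, we are done. Otherwise, the right-continuity of $e$ and the
lower semicontinuity of $t\mapsto E(\chi(t))$ give
\[
  E(\chi(t_1))\le e(t_1)-\delta\le E(\chi^0)-\delta .
\]
Keep the solution up to $t_1$ and continue with a solution from Step~2 whose
initial partition is $\chi(t_1)$. The energy drops at $t_1$, so the concatenation
is a weak solution. Now repeat the procedure with the new piece. Each restart
lowers the initial energy by at least $\delta$, so there are at most
$E(\chi^0)/\delta$ of them. The final solution satisfies \eqref{eq:hidden}.
\end{proof}

\section{Stability of surface diffusion with junctions}

From now on $\chi^*$ is a classical solution on $[0,T^*]$. The constants $c,C>0$,
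and those implicit in $\lesssim$ and $\approx$, depend only on this solution and
on the surface tensions. Our second main result reads as follows.

\begin{theorem}\label{thm:stability}
Let $\chi^*$ be a classical solution in the sense of
Definition~\ref{def:classical}. There are functions
$\psi_i\in C^1(\T\times[0,T^*])$ and continuous extensions $\xi_{ij}$ of the
normals $\nu^*_{ij}$ with the following property. For every weak solution in the
sense of Definition~\ref{def:weak}, the relative energy
\begin{equation}\label{eq:relen}
  \cE(t)\coloneqq E(\mu(t))-E(\chi^*(t))
  -\sum_i\int(\chi_i-\chi_i^*)\psi_i\,dx
\end{equation}
satisfies, for a.e.\ $t\in[0,T^*]$,
\begin{equation}\label{eq:main}
  c\,\|\chi(t)-\chi^*(t)\|_{L^1}^2
  +c\sum_{i<j}\int\big(|p-\xi_{ij}|^2+\vartheta_i^2+\vartheta_j^2\big)\,d\mu_{ij}(t)
  \le\cE(t)\le e^{Ct}\cE(0).
\end{equation}
If $\chi^0=\chi^*(0)$, then $\chi(t)=\chi^*(t)$ for all $t\in[0,T^*]$. In this
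case, also $\mu(t)=\mu^{\chi^*(t)}$ and $J_{ij}=-\nabla_\Sigma H^*_{ij}$ for
a.e.\ $t\in[0,T^*]$.
\end{theorem}

Note that $\cE(0)\le E(\chi^0)-E(\chi^*(0))+C\|\chi^0-\chi^*(0)\|_{L^1}$. Thus
the initial partitions need only be close in volume and in energy.

The proof rests on three statements, which we prove in Section~\ref{sec:aux}. The
first extends the geometric quantities of the classical solution to the whole
torus.

\begin{proposition}\label{prop:fields}
There are functions $P_i\in\cC^{1+\alpha}$, vector fields $\eta_i\in\cC^\alpha$
and an antisymmetric matrix field $A\in\cC^\alpha$ such that, with
$\xi_{ij}\coloneqq(\eta_i-\eta_j)/\sigma_{ij}$,
\begin{equation}\label{eq:fields}
  P_i-P_j=\sigma_{ij}H^*_{ij},\qquad \xi_{ij}=\nu^*_{ij},\qquad
  \div\xi_{ij}=H^*_{ij},\qquad A\nu^*_{ij}=-\nabla_\Sigma H^*_{ij}
\end{equation}
on $\Sigma^*_{ij}\setminus Z$. The field $B\coloneqq\div A$ is of class
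$\cC^{1+\alpha}$, and its flow transports the phases, interfaces and vertices of
$\chi^*$.
\end{proposition}

Errors will be measured with the weights
\[
  w_i\coloneqq\frac{r^{\alpha-1}\vartheta_i}{r+\vartheta_i}\gtrsim\vartheta_i,
  \qquad
  W_i\coloneqq(r+\vartheta_i)^{\alpha-2}\vartheta_i^2\gtrsim\vartheta_i^2 .
\]
Away from the vertices, $w_i\approx\vartheta_i$ and $W_i\approx\vartheta_i^2$. In
a patch around a vertex, $\vartheta_i\lesssim r$ for present $i$, so that
\begin{equation}\label{eq:weights}
  \begin{aligned}
  w_i&\approx r^{\alpha-2}\vartheta_i,&W_i&\approx r^{\alpha-2}\vartheta_i^2
  &&\text{for present }i,\\
  w_k&\approx r^{\alpha-1},&W_k&\approx1&&\text{for absent }k.
  \end{aligned}
\end{equation}

\begin{lemma}\label{lem:vanish}
Let $i\ne j$ and suppose that $u$ vanishes on $\Sigma^*_{ij}\setminus Z$. With
constants depending on $u$, the following holds.
\begin{enumerate}[(a)]
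\item If $u\in\cO^{\alpha-1}$, then $|u|\lesssim w_i+w_j$.
\item If $u\in\cC^\alpha$, then $|u|^2\lesssim W_i+W_j$.
\item If $u\in\cC^\alpha$ and $\nabla u$ also vanishes on
  $\Sigma^*_{ij}\setminus Z$, then $|u|\lesssim W_i+W_j$.
\end{enumerate}
\end{lemma}

For a time $t\in[0,T^*]$, a partition $\chi$ and a varifold $\mu$ for $\chi$,
define
\[
  \cD\coloneqq\sum_{i<j}\int\big(|p-\xi_{ij}|^2+W_i+W_j\big)\,d\mu_{ij}
  +\sum_i\int\chi_iw_i\,dx
\]
and the volume error
\[
  \cF\coloneqq\sum_i\int\chi_i\vartheta_i\,dx
  =-\sum_i\int(\chi_i-\chi_i^*)f_i\,dx .
\]

\begin{proposition}\label{prop:coercive}
There are constants $c,K>0$ such that, for all $t$, $\chi$ and $\mu$,
\[
  E(\mu)-E(\chi^*)-\sum_i\int(\chi_i-\chi_i^*)P_i\,dx+K\cF\ge c\,\cD .
\]
\end{proposition}

We will twice use the elementary identity
\begin{equation}\label{eq:bulk}
  \sum_i(\chi_i-\chi_i^*)g_i=\sum_{i\ne j}\chi_i\chi_j^*\,(g_i-g_j).
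\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Set $\psi_i\coloneqq P_i+Kf_i\in\cC^{1+\alpha}$. Then
Proposition~\ref{prop:coercive} says that $\cE\ge c\,\cD$. The charts show that
$|\{0<\vartheta_i(\cdot,t)<s\}|\lesssim s$. Hence, for every $s>0$,
\[
  \|\chi-\chi^*\|_{L^1}\lesssim\sum_i\int\chi_i(1-\chi_i^*)\,dx\lesssim s+\cF/s .
\]
It follows that $\|\chi-\chi^*\|_{L^1}^2\lesssim\cF\lesssim\cD$, which proves the
first inequality in \eqref{eq:main}.

\emph{Step 1: The relative energy inequality.}
Let $D_t\coloneqq\partial_t+B\cdot\nabla$ and
$G_{ij}\coloneqq\nabla^p(\psi_i-\psi_j)/\sigma_{ij}$. Since $A$ is continuous and
$\div A$ is $C^1$, mollification shows that $A(\cdot,t)$ is admissible in
\eqref{eq:W2}. We add the time integral of \eqref{eq:W2} to \eqref{eq:W3} and
subtract \eqref{eq:W1} with $\zeta_i=\psi_i$. This gives
\begin{align*}
  \Big[E(\mu)-\sum_i\int\chi_i\psi_i\,dx\Big]_0^t
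  \le{}&\int_0^t\sum_{i<j}\sigma_{ij}\int
  \big(\div^pB-|J_{ij}|^2+J_{ij}\cdot(Ap-G_{ij})\big)\,d\mu_{ij}\,dt'\\
  &-\int_0^t\sum_i\int\chi_i\partial_t\psi_i\,dx\,dt'.
\end{align*}
We complete squares,
\[
  -|J|^2+J\cdot(Ap-G)
  =-\tfrac12|J-Ap|^2-\tfrac12|J+G|^2+\tfrac12|Ap+G|^2-Ap\cdot G .
\]
By \eqref{eq:flux}, the last term contributes
$-\sum_i\int\chi_iB\cdot\nabla\psi_i\,dx$. On the other hand, $\chi^*$ is
transported by the divergence-free field $B$. With $\mu^*=\mu^{\chi^*}$, we
therefore have
\[
  \frac{d}{dt}\Big(E(\chi^*)-\sum_i\int\chi_i^*\psi_i\,dx\Big)
  =\sum_{i<j}\sigma_{ij}\int\div^pB\,d\mu^*_{ij}-\sum_i\int\chi_i^*D_t\psi_i\,dx .
\]
Subtracting, we arrive at
\begin{equation}\label{eq:rei}
  \cE(t)+\frac12\int_0^t\sum_{i<j}\sigma_{ij}\int|J_{ij}-Ap|^2\,d\mu_{ij}\,dt'
  \le\cE(0)+\int_0^t(R_1+R_2)\,dt',
\end{equation}
where
\begin{align*}
  R_1&\coloneqq\frac12\sum_{i<j}\sigma_{ij}\int|Ap+G_{ij}|^2\,d\mu_{ij},\\
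  R_2&\coloneqq\sum_{i<j}\sigma_{ij}\int\div^pB\,d(\mu_{ij}-\mu^*_{ij})
  -\sum_i\int(\chi_i-\chi_i^*)D_t\psi_i\,dx .
\end{align*}

\emph{Step 2: Estimate of $R_1$.}
Replacing $p$ by $\xi_{ij}$ in $Ap+G_{ij}$ causes an error of at most
$C|p-\xi_{ij}|$. The resulting field
\[
  A\xi_{ij}+\sigma_{ij}^{-1}(\Id-\xi_{ij}\otimes\xi_{ij})\nabla(\psi_i-\psi_j)
\]
is of class $\cC^\alpha$. It vanishes on $\Sigma^*_{ij}$ by \eqref{eq:fields},
because $\psi_i-\psi_j=\sigma_{ij}H^*_{ij}$ there.
Lemma~\ref{lem:vanish}(b) gives $R_1\lesssim\cD$.

\emph{Step 3: Estimate of $R_2$.}
Near a vertex we have $B-z'(t)\in\cO^1$. Hence $D_t$ maps each of the classes
$\cO^\beta$ and $\cC^\alpha$ into itself. Moreover, $D_t$ is a derivative tangent
to the space-time interfaces $\Sigma^*_{ij}$.

The fields $\theta_i=D_t\eta_i-\nabla B\,\eta_i$ are of class $\cC^\alpha$, and
$\div\theta_i=D_t\div\eta_i$ since $\div B=0$. We insert them into
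\eqref{eq:gauss}, both for $\mu$ and for $\mu^*$, and find
\begin{equation}\label{eq:R2}
  R_2=\sum_{i<j}\sigma_{ij}\int F_{ij}\,d(\mu_{ij}-\mu^*_{ij})
  +\sum_i\int(\chi_i-\chi_i^*)g_i\,dx,
\end{equation}
where
\[
  F_{ij}\coloneqq-p\cdot\nabla B\,(p-\xi_{ij})-p\cdot D_t\xi_{ij},\qquad
  g_i\coloneqq D_t(\div\eta_i-\psi_i)\in\cO^{\alpha-1}.
\]
By \eqref{eq:fields}, $\div\eta_i-\psi_i=\div\eta_j-\psi_j$ on
$\Sigma^*_{ij}\setminus Z$, so $g_i=g_j$ there as well. Since $w_j=0$ in
$\Omega_j^*$, identity \eqref{eq:bulk} and Lemma~\ref{lem:vanish}(a) bound the
second sum in \eqref{eq:R2} by $C\sum_i\int\chi_iw_i\,dx$.

For the first sum we rearrange terms as in~\cite{FHLS,KL}. Dropping the indices,
put
\[
  e\coloneqq p-\xi,\quad b\coloneqq\xi\cdot\nabla B\,\xi,\quad
  u\coloneqq\tfrac12(1-|\xi|^2),\quad
  S\coloneqq D_t\xi+(\nabla B)^T\xi-b\,\xi .
\]
Using $e\cdot\xi=u-\frac12|e|^2$, we obtain
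\[
  F=-e\cdot\nabla B\,e+\tfrac12b|e|^2-e\cdot S-bu+D_tu .
\]
The functions $S$, $u$ and $D_tu$ are of class $\cC^\alpha$. On
$\Sigma^*_{ij}\setminus Z$ we have $S=0$, since this is the evolution equation
for the normal of a hypersurface transported by $B$. There we also have $u=0$ and
\[
  -\nu^*\cdot\nabla u=\nu^*\cdot\nabla\xi\,\nu^*=\div\xi-\div_\Sigma\nu^*=0,
\]
so that $\nabla u=0$. Consequently $D_tu$ and
$\nabla D_tu=D_t\nabla u+(\nabla B)^T\nabla u$ vanish there too. Parts (b) and
(c) of Lemma~\ref{lem:vanish} now give
\[
  |F_{ij}|\lesssim|p-\xi_{ij}|^2+W_i+W_j .
\]
The right-hand side vanishes $\mu^*_{ij}$-almost everywhere. Hence
$R_2\lesssim\cD$.

\emph{Step 4: Conclusion.}
We have shown that $R_1+R_2\le C\cE$. Gronwall's inequality, applied to
\eqref{eq:rei}, completes the proof of \eqref{eq:main}.

If $\chi^0=\chi^*(0)$, then $\cE(t)=0$ for a.e.\ $t$, and $\chi=\chi^*$ by
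continuity in time. By \eqref{eq:main}, $\mu_{ij}$ is concentrated on
$\{(x,\nu^*_{ij}(x)):x\in\Sigma^*_{ij}(t)\}$. Let $m_{ij}=m_{ji}$ be the spatial
marginal of $\mu_{ij}-\mu^*_{ij}$. Then \eqref{eq:gauss} gives
$\sum_{j\ne i}\nu^*_{ij}m_{ij}=0$ for each $i$. At any point, the vectors
$\nu^*_{ij}$ with $j\in I\setminus\{i\}$ are linearly independent. Thus
$m_{ij}=0$, that is, $\mu=\mu^*$. Finally, \eqref{eq:rei} yields
$J_{ij}=A\nu^*_{ij}=-\nabla_\Sigma H^*_{ij}$.
\end{proof}

\begin{remark}
The proof also applies to solutions defined by a De Giorgi inequality, as
in~\cite{KL}. One may allow different tangential fields $J$ in \eqref{eq:W1} and
$J'$ in \eqref{eq:W2}, with $\frac12|J|^2+\frac12|J'|^2$ in place of $|J|^2$ in
\eqref{eq:W3}. The two negative squares in Step~1 then become
$-\frac12|J'-Ap|^2-\frac12|J+G|^2$, and the rest is unchanged. Only the case
$s=0$ of \eqref{eq:W3} is used.
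\end{remark}

\section{Auxiliary results}\label{sec:aux}

It remains to prove Lemma~\ref{lem:vanish} and Propositions~\ref{prop:fields}
and~\ref{prop:coercive}.

\begin{proof}[Proof of Lemma~\ref{lem:vanish}]
By compactness it suffices to argue in a patch. If $i$ or $j$ is absent, the
claims reduce to $|u|\lesssim r^{\alpha-1}$ in (a) and to $|u|\lesssim1$ in (b)
and (c). So let both be present, and put $s=\vartheta_i+\vartheta_j$.

In the chart, raising the values of $f_i$ and $f_j$ to $\max_kf_k$ moves a given
point to a point of $\Sigma^*_{ij}$ at distance at most $Cs$. Suppose that
$s\le cr$ with $c$ small. Then $r$ stays comparable along the segment between the
two points, and Taylor's formula bounds $|u|$ by a multiple of
\[
  r^{\alpha-2}s\ \text{ in (a)},\qquad r^{\alpha-1}s\ \text{ in (b)},\qquad
  r^{\alpha-2}s^2\ \text{ in (c)}.
\]
If $s\ge cr$, the same bounds follow from $|u|\lesssim r^{\alpha-1}$ in (a) and
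from $|u|\lesssim r^\alpha$ in (b) and (c). The latter holds because $u$ vanishes
at the vertex, if the patch contains one. We conclude by \eqref{eq:weights} and
$r\le1$.
\end{proof}

\subsection{Pressures and normals}

A \emph{cocycle} is a family of functions $u_{ij}=-u_{ji}$ on
$\Sigma^*_{ij}\setminus Z$ with $u_{ij}+u_{jk}+u_{ki}=0$ on the triple junctions.
It is of a given class if each $u_{ij}$ is the restriction of a function in that
class. By \eqref{eq:junction}, the families $\sigma_{ij}\nu^*_{ij}$ and
$\sigma_{ij}\nabla_\Sigma H^*_{ij}$ are cocycles of class $\cC^\alpha$, and
$\sigma_{ij}H^*_{ij}$ is a cocycle of class $\cC^{1+\alpha}$. Any three of the
four phases at a vertex meet along a triple line that ends there. So for a
continuous cocycle the cyclic sums also vanish at the vertices. At every point,
its values are then of the form
\begin{equation}\label{eq:pointwise}
  u_{ij}=c_i-c_j\quad(i,j\in I),\qquad\text{with }c_i=u_{ii_0},\ c_{i_0}=0 .
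\end{equation}

\begin{lemma}\label{lem:cocycle}
A cocycle of class $\cO^\beta$ or $\cC^\alpha$ can be written as
$u_{ij}=u_i-u_j$, with functions $u_i$ of the same class on $\T\times[0,T^*]$.
Moreover, $\sigma_{ij}H^*_{ij}=P_i-P_j$ with $P_i\in\cC^{1+\alpha}$.
\end{lemma}

\begin{proof}
Local solutions can be glued by a partition of unity, and we may take $u_k=0$ for
absent $k$. If at most two phases are present, there is nothing to prove.

Suppose that $I=\{1,2,3\}$, and extend the $u_{ij}$ smoothly. Their cyclic sum
vanishes on $\{f_1=f_2=f_3\}$. By Hadamard's lemma in the chart,
\[
  u_{12}+u_{23}+u_{31}=(f_1-f_2)b_1+(f_2-f_3)b_2
\]
with smooth $b_1,b_2$. A solution is given by
\[
  u_1=u_{12}-(f_1-f_2)b_1,\qquad u_2=0,\qquad u_3=-u_{23}+(f_2-f_3)b_2 .
\]
This construction maps bounded subsets of $C^\infty$ to bounded subsets of
$C^\infty$.

Next, consider a vertex and a cocycle of class $\cO^\beta$. In the chart, the
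cluster is a fixed cone which has only triple junctions in the annulus
$\frac14\le|y|\le4$. For small $\lambda=2^{-n}$, the rescaled data
$\lambda^{-\beta}u_{ij}(\lambda y,t)$ are bounded in $C^\infty$ on this annulus.
The previous construction gives solutions on $\frac12\le|y|\le2$ which are
bounded in $C^\infty$ uniformly in $n$. We scale them back and glue them with a
dyadic partition of unity. The result is a solution of class $\cO^\beta$. We
refer to this as the \emph{dyadic argument}.

For a cocycle of class $\cC^\alpha$, we first subtract its values
\eqref{eq:pointwise} at the vertex, which are smooth in $t$. What remains is a
cocycle of class $\cO^\alpha$.

Finally, write $\sigma_{ij}H^*_{ij}=c_i-c_j$ and
$\sigma_{ij}\nabla_\Sigma H^*_{ij}=g_i-g_j$ at the vertex, by
\eqref{eq:pointwise}. Consider the cocycle
\[
  \sigma_{ij}H^*_{ij}-(c_i-c_j)-(g_i-g_j)\cdot(x-z(t)).
\]
It has an extension in $\cC^{1+\alpha}$ which vanishes at the vertex and whose
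gradient there is parallel to $\nu^*_{ij}$. We remove this gradient by
subtracting $f_i-f_j$ times a smooth function of $t$, which changes nothing on
$\Sigma^*_{ij}$. Hence this cocycle is of class $\cO^{1+\alpha}$, and the last
claim follows.
\end{proof}

\begin{lemma}\label{lem:eta}
There are $\eta_i\in\cC^\alpha$ with $\eta_i-\eta_j=\sigma_{ij}\nu^*_{ij}$ and
$\div(\eta_i-\eta_j)=P_i-P_j$ on $\Sigma^*_{ij}\setminus Z$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:cocycle} provides $\eta_i^0\in\cC^\alpha$ with the first property.
Let $h_i\coloneqq P_i-\div\eta_i^0\in\cO^{\alpha-1}$. In a patch, the fields
$\nabla(f_i-f_{i_0})$, $i\in I\setminus\{i_0\}$, are linearly independent. Using
their dual basis, we find $Y\in\cO^{\alpha-1}$ with
\[
  Y\cdot\nabla(f_i-f_j)=h_i-h_j\qquad\text{for all }i,j\in I .
\]
Set $\eta_i\coloneqq\eta_i^0+(f_i-f_{i_0})Y$ for present $i$ and
$\eta_k\coloneqq\eta_k^0$ for absent $k$. These fields are of class $\cC^\alpha$,
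because $f_i-f_{i_0}\in\cO^1$. They have both properties in the patch, since
$f_i=f_j$ on $\Sigma^*_{ij}$.

Now glue with a partition of unity $(\varphi_a)$. On $\Sigma^*_{ij}$, the
additional term in the divergence is
$\sigma_{ij}\nu^*_{ij}\cdot\sum_a\nabla\varphi_a=0$.
\end{proof}

\subsection{A potential for the fluxes}

Together with Lemmas~\ref{lem:cocycle} and~\ref{lem:eta}, the next lemma proves
Proposition~\ref{prop:fields}. We write
$J^*_{ij}\coloneqq-\nabla_\Sigma H^*_{ij}$.

\begin{lemma}\label{lem:A}
There is an antisymmetric $A\in\cC^\alpha$ with $A\nu^*_{ij}=J^*_{ij}$ on
$\Sigma^*_{ij}$, such that $B=\div A$ is of class $\cC^{1+\alpha}$ and transports
the cluster.
\end{lemma}

\begin{proof}
\emph{Step 1: A single point.}
By \eqref{eq:pointwise}, at any given point we can write
\[
  \sigma_{ij}\nu^*_{ij}=v_i-v_j,\qquad\sigma_{ij}J^*_{ij}=g_i-g_j\qquad(i,j\in I)
\]
with $v_{i_0}=g_{i_0}=0$. The points $v_i$ have the same mutual distances as the
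points $q_i$, $i\in I$. By \eqref{eq:sigma}, the vectors $v_i$, $i\ne i_0$, are
thus linearly independent. Let $(v^i)$ be the dual basis of their span. The
fluxes are tangential, so $(g_i-g_j)\cdot(v_i-v_j)=0$ for all $i,j\in I$. This
means that the matrix $(g_i\cdot v_j)$ is antisymmetric. Therefore
\[
  \bar A\coloneqq\sum_{i\ne i_0}(g_i\otimes v^i-v^i\otimes g_i)
  +\sum_{i,j\ne i_0}(g_i\cdot v_j)\,v^i\otimes v^j
\]
is antisymmetric. It satisfies $\bar Av_i=g_i$, that is,
$\bar A\nu^*_{ij}=J^*_{ij}$ at the given point. Along a vertex, $\bar A$ is a
smooth function of $t$.

\emph{Step 2: Triple junctions.}
The condition $A\nu^*_{ij}=J^*_{ij}$ is preserved by gluing, so we may solve it
locally. If only $i$ and $j$ are present, we extend
\[
  A_{ij}\coloneqq J^*_{ij}\otimes\nu^*_{ij}-\nu^*_{ij}\otimes J^*_{ij}.
\]

At junctions we use differential forms, with $t$ as a parameter. Contraction with
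the volume form identifies vector fields with $(d-1)$-forms and antisymmetric
matrix fields with $(d-2)$-forms. We normalize so that $\div$ becomes the
exterior derivative. The form of $B$ pulls back to zero on a hypersurface if and
only if $B\cdot\nu=0$, and the form of $A$ does so if and only if $A\nu=0$. We
therefore seek a form whose pull-back to each interface is the pull-back
$\omega_{ij}$ of the form of $A_{ij}$. The forms $\omega_{ij}$ have the following
property:
\begin{quote}
$(*)$ At each point of a triple junction, the three forms are restrictions of one
form on $\R^d$, and so are their exterior derivatives.
\end{quote}
The first part is Step~1. For the second, \eqref{eq:flux-smooth} and
$-\div_\Sigma J^*_{ij}=V^*_{ij}=B_0\cdot\nu^*_{ij}$ show that $d\omega_{ij}$ is
the pull-back of the form $\beta_0$ of the field $B_0$ in \eqref{eq:B0}.
Property $(*)$ persists if we subtract the pull-backs of a smooth form.

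After a linear change of the chart, the three interfaces are
$\{(se_k,y'):s\ge0\}$, where $y'\in\R^{d-2}$, $e_1=(1,0)$, $e_2=(0,1)$ and
$e_3=(-1,-1)$. Write the three forms as
\[
  \omega_k=a_k(s)\,dy'+ds\wedge b_k(s).
\]
Here $dy'$ is the volume form of $\R^{d-2}$, $b_k$ is a $(d-3)$-form in $y'$, and
the dependence on $y'$ is suppressed. If $d=2$, then $b_k=0$. We have
$d\omega_k=ds\wedge(\partial_sa_k\,dy'-d_{y'}b_k)$. Since $e_1+e_2+e_3=0$,
property $(*)$ gives
\begin{equation}\label{eq:compat}
  a_1=a_2=a_3,\qquad\sum_kb_k=0,\qquad\sum_k\partial_sa_k=0\qquad\text{at }s=0 .
\end{equation}
Extend the coefficients to $s<0$ by a continuous linear extension operator on
$C^\infty$. After subtracting the pull-backs of
\[
  \big(a_1(y_1)+a_2(y_2)-a_1(0)\big)\,dy'+dy_1\wedge b_1(y_1)+dy_2\wedge b_2(y_2),
\]
we may assume that $\omega_1=\omega_2=0$. Then \eqref{eq:compat} gives
$a_3=s^2\tilde a(s)$ and $b_3=s\,\tilde b(s)$ with smooth $\tilde a,\tilde b$.
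The form
\[
  y_1y_2\,\tilde a(-y_1)\,dy'+y_2\,dy_1\wedge\tilde b(-y_1)
\]
pulls back to zero on the first two interfaces and to $\omega_3$ on the third.
This solves the local problem, again with uniform bounds in $C^\infty$ for
bounded data.

\emph{Step 3: Vertices.}
Now $d=3$. Subtract the form of the matrix $\bar A(t)$ from Step~1. The remaining
data are of class $\cO^\alpha$ and still satisfy $(*)$. The dyadic argument,
applied to Step~2, solves the problem near the vertex. After gluing, we have a
global field $A\in\cC^\alpha$ with the correct fluxes. So far its divergence is
only of class $\cO^{\alpha-1}$, and we now correct this.

Let $\omega$ be the $1$-form of $A$. Near a vertex, the $2$-form
$\gamma\coloneqq\beta_0-d\omega$ is of class $\cO^{\alpha-1}$ and pulls back to
zero on all interfaces. In the chart we use the homotopy operator of the
Poincar\'e lemma, given on $k$-forms by
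\[
  (\cK\gamma)(y)\coloneqq\int_0^1\lambda^{k-1}\,\iota_y\big(\gamma(\lambda y)\big)\,d\lambda .
\]
Differentiation under the integral shows that $\cK\gamma\in\cO^\alpha$. The
interfaces are cones, so $\cK\gamma$ pulls back to zero on them. The pull-back of
$\gamma$ under $y\mapsto\lambda y$ is $O(\lambda^{1+\alpha})$ as $\lambda\to0$.
Hence the homotopy formula $d\cK\gamma=\gamma-\cK d\gamma$ holds for $y\ne0$, and
\[
  d(\omega+\cK\gamma)=\beta_0-\cK d\beta_0 .
\]
We have $d\beta_0=(\div B_0)\,dx=g\,dy$ with $g\in\cC^\alpha$. Thus
$\cK d\beta_0=\tilde g\,\iota_y\,dy$, where
$\tilde g(y)=\int_0^1\lambda^2g(\lambda y)\,d\lambda$ is of class $\cC^\alpha$.
This is the form of the vector field
\[
  \tilde g\,(\det\nabla y)\,(\nabla y)^{-1}y .
\]
It is the product of a matrix of class $\cC^\alpha$ and the function
$y\in\cC^{1+\alpha}$, which vanishes at the vertex. Such a product is of class
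$\cC^{1+\alpha}$. We replace $\omega$ by $\omega+\varphi\,\cK\gamma$, where the
cutoff $\varphi$ equals one near the vertex. The fluxes are unchanged, and now
$B=\div A\in\cC^{1+\alpha}$. Since $A(\cdot,t)\in W^{1,1}$, this is also the
distributional divergence.

\emph{Step 4: Transport.}
By \eqref{eq:flux-smooth}, $B\cdot\nu^*_{ij}=V^*_{ij}=B_0\cdot\nu^*_{ij}$ on
$\Sigma^*_{ij}$, up to the junctions by continuity. So $B-B_0$ is tangent to the
interfaces and to the triple junctions, and it vanishes at the vertices. As $B$
is $C^1$, its flow preserves each of these strata, and hence the phases.
\end{proof}

\subsection{Coercivity of the relative energy}

The fields $\eta_i$ need not satisfy $|\eta_i-\eta_j|\le\sigma_{ij}$. We correct
them to a paired calibration which also gains the singular weights. The treatment
of absent phases by a projection follows~\cite{FHLS}.

\begin{lemma}\label{lem:calibration}
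There are continuous vector fields $\theta_i$, with
$\theta_i(\cdot,t)\in W^{1,1}$, such that for all $t$ and $i\ne j$
\begin{align}
  \theta_i-\theta_j&=\sigma_{ij}\nu^*_{ij}
  &&\text{on }\Sigma^*_{ij},\label{eq:cal1}\\
  \sigma_{ij}-(\theta_i-\theta_j)\cdot p
  &\ge c\big(|p-\xi_{ij}|^2+W_i+W_j\big)
  &&\text{on }\T\times\mathbb S^{d-1},\label{eq:cal2}\\
  \div(\theta_i-\theta_j)-(P_i-P_j)&\ge c\,w_i-C\vartheta_i
  &&\text{a.e.\ in }\Omega^*_j .\label{eq:cal3}
\end{align}
\end{lemma}

\begin{proof}
We first work in a patch around a point $(x_0,t_0)$, with set $I$ of present
phases.

\emph{Step 1: Constant vectors.}
The points $\bar\eta_i\coloneqq\eta_i(x_0,t_0)$, $i\in I$, form a simplex
congruent to $(q_i)_{i\in I}$. Let $v_i$ be the vector from its circumcenter to
$\bar\eta_i$. Since $|v_i|=|v_j|$, we have $v_i\cdot\xi_{ij}=\sigma_{ij}/2$ at
$(x_0,t_0)$. After shrinking the patch,
\begin{equation}\label{eq:v}
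  v_i\cdot\xi_{ij}\ge\sigma_{ij}/4\qquad\text{for all distinct }i,j\in I .
\end{equation}
For absent $k$, project $q_k$ orthogonally onto the affine hull of
$(q_i)_{i\in I}$, and let $\bar\eta_k$ be the image of this projection under the
congruence. By affine independence, $q_k-q_l$ is not parallel to this hull for
any $l\ne k$. Hence
\begin{equation}\label{eq:strict}
  |\bar\eta_k-\bar\eta_l|<\sigma_{kl}\qquad\text{for }k\notin I,\ l\ne k .
\end{equation}

\emph{Step 2: The Hardy fields.}
If $(x_0,t_0)\notin Z$, put $\varrho\coloneqq1$ and $X_i\coloneqq0$ for all $i$.
Otherwise $d=3$ and $\#I=4$, and we put
\[
  \varrho\coloneqq\sum_{l\in I}\vartheta_l\approx r .
\]
For $i\in I$, use the coordinates $y_l=f_l-f_i$, $l\in I\setminus\{i\}$, and
define
\[
  \hat X_l\coloneqq-\varrho^{\alpha-2}\vartheta_i\vartheta_l,\qquad
  X_i\coloneqq|\det\nabla y|\,(\nabla y)^{-1}\hat X .
\]
This field is continuous and locally Lipschitz away from the vertex, with
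$|\nabla X_i|\lesssim r^{\alpha-1}$. By Piola's identity,
$\div X_i=|\det\nabla y|\,\div_y\hat X$.

Let $j\in I\setminus\{i\}$, and let $l,l'$ be the two remaining present phases.
In $\Omega_j^*$ we have $\vartheta_j=0$, $\vartheta_i=y_j$,
$\vartheta_l=y_j-y_l$ and $\vartheta_{l'}=y_j-y_{l'}$. Therefore $\hat X_j=0$ and
\[
  \div_y\hat X=\varrho^{\alpha-2}\vartheta_i
  \Big(2-(2-\alpha)\frac{\vartheta_l+\vartheta_{l'}}{\varrho}\Big)
  \ge\alpha\,\varrho^{\alpha-2}\vartheta_i\qquad\text{in }\Omega_j^* .
\]
Since $\hat X_j\le0$ everywhere, we also have, throughout the patch,
\begin{equation}\label{eq:X}
  X_i\cdot n_{ij}\le0,\qquad |X_i|\lesssim r^{\alpha-1}\vartheta_i
  \qquad\text{for distinct }i,j\in I .
\end{equation}
For absent $k$, let $X_k\coloneqq r^{\alpha-1}(x-z(t))$, whose divergence is
$(2+\alpha)r^{\alpha-1}$. In view of \eqref{eq:weights}, in both cases
\begin{equation}\label{eq:hardy}
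  \div X_i\gtrsim w_i\qquad\text{in }\Omega_j^*,\ j\ne i .
\end{equation}

\emph{Step 3: The local calibration.}
For $i\in I$ let $U_i\coloneqq\varrho^{\alpha-2}\vartheta_i^2\approx W_i$. With
constants $\Lambda,\Lambda'>0$, set
\[
  \theta_i\coloneqq\eta_i-\Lambda U_iv_i+\Lambda'X_i\quad(i\in I),\qquad
  \theta_k\coloneqq\bar\eta_k+\Lambda'X_k\quad(k\notin I).
\]
We will choose first $\Lambda$, then $\Lambda'$, and then shrink the patch. The
constants $C$ below do not grow when the patch shrinks. Note that
$\theta_i=\eta_i$ wherever $\vartheta_i=0$, which gives \eqref{eq:cal1}.

Let $i,j\in I$, $U\coloneqq U_i+U_j$ and $e\coloneqq|p-\xi_{ij}|$.
Lemma~\ref{lem:vanish} yields
\[
  \big|1-|\xi_{ij}|^2\big|\le CU,\qquad|n_{ij}-\xi_{ij}|\le C\sqrt U .
\]
For the first bound we use that $\nabla|\xi_{ij}|^2=0$ on
$\Sigma^*_{ij}\setminus Z$, because $\xi_{ij}=\nu^*_{ij}$ and
$\div\xi_{ij}=\div_\Sigma\nu^*_{ij}$ there. From
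$1-\xi_{ij}\cdot p=\frac12e^2+\frac12(1-|\xi_{ij}|^2)$, \eqref{eq:v} and
\eqref{eq:X}, we get
\begin{equation}\label{eq:local}
  \sigma_{ij}-(\theta_i-\theta_j)\cdot p
  \ge\frac{\sigma_{ij}}2e^2+\Big(\frac{\Lambda\sigma_{ij}}4-C\Big)U
  -C\Lambda Ue-C\Lambda'r^{\alpha/2}\sqrt U\big(e+\sqrt U\big).
\end{equation}
The last term occurs only in a vertex patch. Fix $\Lambda$ so that
$\Lambda\sigma_{ij}/4-C\ge1$ for all pairs.

Next we check \eqref{eq:cal3}. If $\Omega_j^*$ meets the patch, then $j\in I$ and
$\theta_j=\eta_j$ in $\Omega_j^*$. For present $i$, Lemma~\ref{lem:vanish}(a)
gives $|\div(\eta_i-\eta_j)-(P_i-P_j)|\le Cw_i$ in $\Omega^*_j$, and
$|\nabla U_i|\le Cw_i$. For absent $i$, we have
$|\div\eta_j|+|P_i-P_j|\le Cr^{\alpha-1}\le Cw_i$. In both cases
\[
  \div(\theta_i-\theta_j)-(P_i-P_j)\ge\Lambda'\div X_i-C(1+\Lambda)w_i
  \qquad\text{in }\Omega_j^* .
\]
In a patch without vertex this proves \eqref{eq:cal3}, since
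$w_i\approx\vartheta_i$. In a vertex patch it proves \eqref{eq:cal3} by
\eqref{eq:hardy}, once we fix $\Lambda'$ large enough.

Finally we shrink the patch. As $(x,t)\to(x_0,t_0)$ we have $U\to0$, and $r\to0$
in the vertex case. Young's inequality then absorbs the last two terms of
\eqref{eq:local}, which proves \eqref{eq:cal2} for present $i,j$. Moreover,
$\theta_l\to\bar\eta_l$ for every $l$. If $i$ or $j$ is absent, the left-hand
side of \eqref{eq:cal2} is therefore bounded away from zero by
\eqref{eq:strict}, while the bracket on the right is bounded. So \eqref{eq:cal2}
holds for all pairs.

\emph{Step 4: Gluing.}
Cover $\T\times[0,T^*]$ by finitely many such patches, with fields $\theta_i^a$
and a smooth partition of unity $(\varphi_a)$. Put
$\theta_i\coloneqq\sum_a\varphi_a\theta_i^a$. Conditions \eqref{eq:cal1} and
\eqref{eq:cal2} are preserved by convex combinations. In $\Omega_j^*$ we have
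$\theta_j^a=\eta_j$, and $\sum_a\nabla\varphi_a=0$. The additional term in
\eqref{eq:cal3} thus equals $\sum_a\nabla\varphi_a\cdot(\theta_i^a-\eta_i)$. By
construction,
\[
  |\theta_i^a-\eta_i|\lesssim\vartheta_i+rw_i .
\]
Since $w_i\le r^{\alpha-2}\vartheta_i$, we have
$rw_i\le\eps w_i+\eps^{\alpha-1}\vartheta_i$ for every $\eps>0$. Taking $\eps$
small shows that \eqref{eq:cal3} persists, with new constants.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coercive}]
Insert the fields $\theta_i$ into \eqref{eq:gauss}, for $\mu$ and for
$\mu^{\chi^*}$. By \eqref{eq:cal1}, the second choice gives
$\sum_i\int\chi_i^*\div\theta_i\,dx=E(\chi^*)$. Together with \eqref{eq:bulk}, we
obtain
\begin{align*}
  E(\mu)-E(\chi^*)-\sum_i\int(\chi_i-\chi_i^*)P_i\,dx
  ={}&\sum_{i<j}\int\big(\sigma_{ij}-(\theta_i-\theta_j)\cdot p\big)\,d\mu_{ij}\\
  &+\sum_{i\ne j}\int\chi_i\chi_j^*
  \big(\div(\theta_i-\theta_j)-(P_i-P_j)\big)\,dx .
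\end{align*}
By \eqref{eq:cal2} and \eqref{eq:cal3}, and because $w_i=\vartheta_i=0$ in
$\Omega_i^*$, the right-hand side is at least $c\,\cD-C\cF$. We take $K=C$.
\end{proof}

\end{document}
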